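\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathsf{C}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Sustained oscillations in coagulation]{Sustained oscillations in coagulation:\\ a counterexample to the scaling hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Smoluchowski's coagulation equation with the product kernel $K(x,y)=(xy)^{-p}$. For all large $p$, the solution with monodisperse initial datum does not approach a self-similar form under any rescaling of size. Instead, it returns to a single narrow peak each time the mean size has roughly doubled. The scaling hypothesis is therefore false, even for a smooth, strictly positive, homogeneous kernel and compactly supported data.

By homogenising the Wilhelm--Heinrich oscillator, we also construct strictly positive bounded kernels for which the discrete coagulation--fragmentation equation, with binary reactions only, has a stable limit cycle.
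\end{abstract}

\maketitle

\section{Introduction}

Boros and Hofbauer \cite{BH} obtain oscillations in mass-conserving bimolecular networks in two steps. They first locate the oscillation in a network that is as small as possible. They then enlarge the network so that the oscillation is inherited, balancing the mass with an abundant new species. We study two classical mass-conserving bimolecular networks with infinitely many species, and carry this strategy over to the first. For both, it is an old question whether solutions must settle down, and for both we show that they need not.
\begin{enumerate}[(i)]
\item The \emph{coagulation--fragmentation network} (Section~\ref{sec:CF}) consists of the reactions $\C_i+\C_j\rightleftarrows\C_{i+j}$. The question is whether solutions converge to equilibrium without detailed balance. We construct a stable limit cycle, which is inherited from the Wilhelm--Heinrich oscillator.
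\item The \emph{coagulation network} (Section~\ref{sec:D}) consists of the reactions $\C_i+\C_j\to\C_{i+j}$. The scaling hypothesis predicts convergence to a self-similar form. We disprove it for the rate constants $(ij)^{-p}$ with $p$ large. The oscillation is inherited from the subnetwork $2\C_1\to\C_2$, $2\C_2\to\C_4$, $2\C_4\to\C_8,\ldots$
\end{enumerate}

The first result is a direct application of the strategy. The second is our main result. There the known inheritance theorems do not apply, because the rate constants of the added reactions are prescribed and their effect must be controlled over infinitely many scales of size. The proof uses an invariant set for a return map. Our kernel has the strongly negative degree $-2p$, and we make no claim about kernels of degree close to zero.

Section~\ref{sec:prelim} fixes the terminology and states the results that we use. Earlier work on each of the two problems is discussed at the start of its section.

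\section{Preliminaries}\label{sec:prelim}

\subsection{The coagulation--fragmentation equation}

Let $c_k$ be the concentration of the clusters $\C_k$ of size $k\geq1$. For symmetric nonnegative kernels $a$ and $b$, mass-action kinetics gives
\begin{equation}\label{eq:CF}
\dot c_k=\frac12\sum_{i+j=k}W_{ij}-\sum_{j\geq1}W_{kj},\qquad W_{ij}=a_{ij}c_ic_j-b_{ij}c_{i+j}.
\end{equation}
We only use kernels with
\begin{equation}\label{eq:bounded}
\sup_{i,j}a_{ij}<\infty\quad\text{and}\quad\sup_k\sum_{i+j=k}b_{ij}<\infty.
\end{equation}
The r.h.s.\ of \eqref{eq:CF} is then the sum of a bounded linear and a bounded quadratic map on the Banach space $\mathcal X$ with norm $\sum k^2|c_k|$. Nonnegative solutions stay nonnegative, and the \emph{mass} $\sum kc_k$ is conserved.

\subsection{Smoluchowski's equation}

For a finite measure $c$ on $(0,\infty)$ we write $\langle\phi,c\rangle=\int\phi\,dc$ and $|c|=\langle1,c\rangle$. The restriction of $c$ to a set $A$ is $c|_A$. Smoluchowski's equation with kernel $K$ requires that
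\begin{equation}\label{eq:S}
\frac{d}{dt}\langle\phi,c_t\rangle=\frac12\iint K(x,y)\,[\phi(x+y)-\phi(x)-\phi(y)]\,c_t(dx)\,c_t(dy)
\end{equation}
for all bounded measurable $\phi$. Suppose that $c_0$ has finite mass $\langle x,c_0\rangle$ and is supported in $[x_0,\infty)$ with $x_0>0$, and that $K$ is bounded on $[x_0,\infty)^2$. Then there is a unique global solution, it is supported in $[x_0,\infty)$, and it conserves mass \cite{N}. For the \emph{monodisperse} datum $c_0=\delta_1$, equation \eqref{eq:S} is \eqref{eq:CF} with $a_{ij}=K(i,j)$ and $b=0$.

The \emph{mass distribution} is the probability measure $\mu_t(dx)=x\,c_t(dx)/\langle x,c_t\rangle$. A solution has a \emph{scaling limit} if, for some function $s(t)>0$, the image of $\mu_t$ under $x\mapsto x/s(t)$ converges weakly to a probability measure on $(0,\infty)$ as $t\to\infty$.

\subsection{Inheritance}

A periodic orbit is \emph{linearly stable} if the derivative of its Poincar\'e map has spectral radius less than one. For a reaction network, this is understood relative to the stoichiometric class. The next statement is standard. It holds because the Poincar\'e map is a contraction near its fixed point in an equivalent norm.

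\begin{theorem}\label{thm:persist}
Let a smooth family of vector fields on a Banach space have a linearly stable periodic orbit $\Gamma$ at the parameter value $0$. Then for all small parameter values there is a linearly stable periodic orbit close to $\Gamma$, and it attracts every point of $\Gamma$.
\end{theorem}

We also need a special case of Banaji's theorem on splitting reactions \cite{B}.

\begin{theorem}\label{thm:split}
Suppose that a mass-action network admits a linearly stable positive periodic orbit. Then so does the network in which one reaction $u\to v$ is replaced by $u\to\mathsf N\to v$, where $\mathsf N$ is a new species.
\end{theorem}

\subsection{The Wilhelm--Heinrich oscillator}

The rank-three network
\begin{equation}\label{eq:WH}
\mathsf X\to2\mathsf X,\qquad\mathsf X+\mathsf Y\to\mathsf Y,\qquad\mathsf X\to\mathsf Z\to\mathsf Y\to\mathsf 0
\end{equation}
undergoes a supercritical Andronov--Hopf bifurcation, and thus admits a linearly stable positive periodic orbit; see \cite{WH} and \cite[Section 4]{BH}. It does not conserve mass. \emph{Homogenisation} \cite{BBH,BH} repairs this by adding a species to the reactions. When the new species is abundant, its relative changes are small, and the new system is a regular perturbation of the old one.

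\section{Coagulation--fragmentation oscillator}\label{sec:CF}

Under detailed balance, equation \eqref{eq:CF} has an entropy, which yields convergence to equilibrium for large classes of kernels \cite{C}. Without detailed balance, Fournier and Mischler \cite{FM} proved convergence for strong fragmentation and small mass. Pego and Vel\'azquez \cite{PV} found an Andronov--Hopf bifurcation in a finite closed system, using a reaction that breaks the largest cluster into monomers in a single step. Oscillations were also seen numerically with collision-induced shattering \cite{MKSTB}. Neither model is of the binary form \eqref{eq:CF}, for which, to our knowledge, the question has remained open.

\begin{theorem}\label{thm:CF}
There are kernels $a$ and $b$ for which the following statements hold.
\begin{enumerate}[(i)]
\item All $a_{ij}$ and $b_{ij}$ are positive, and \eqref{eq:bounded} holds.
\item Equation \eqref{eq:CF} has a nonconstant periodic solution in $\mathcal X$ with $c_k>0$ for all $k$.
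\item Its orbit is linearly stable within its hyperplane of constant mass. In particular, it attracts all nearby solutions of the same mass.
\end{enumerate}
\end{theorem}

\begin{proof}
We enlarge \eqref{eq:WH} in four steps.

\emph{Step 1: intermediates.} Apply Theorem~\ref{thm:split} four times to obtain
\begin{equation}\label{eq:WHsplit}
\mathsf X\to\mathsf A\to\mathsf B\to2\mathsf X,\qquad
\mathsf X+\mathsf Y\to\mathsf U\to\mathsf V\to\mathsf Y,\qquad
\mathsf X\to\mathsf Z\to\mathsf Y\to\mathsf 0.
\end{equation}
This network has seven species and rank seven. Fix rate constants for which it has a linearly stable positive periodic orbit.

\emph{Step 2: homogenisation.} Give $\mathsf Y,\mathsf Z,\mathsf X,\mathsf V,\mathsf A,\mathsf U,\mathsf B$ the sizes $4,5,6,7,9,10,12$, and balance each reaction with $\C_1$ or $\C_3$:
\begin{equation}\label{eq:core}
\begin{aligned}
\C_6+\C_3&\to\C_9,&\C_9+\C_3&\to\C_{12},&\C_{12}&\to2\C_6,\\
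\C_6+\C_4&\to\C_{10},&\C_{10}&\to\C_7+\C_3,&\C_7&\to\C_4+\C_3,\\
\C_6&\to\C_5+\C_1,&\C_5&\to\C_4+\C_1,&\C_4&\to\C_3+\C_1.
\end{aligned}
\end{equation}
Keep the rate constants of \eqref{eq:WHsplit}, but multiply the first two by a small $\delta>0$. Add the reactions $2\C_1\rightleftarrows\C_2$ and $\C_1+\C_2\rightleftarrows\C_3$, with forward rate constants $\delta$ and backward rate constants $1$.

Let $u=(c_4,c_5,c_6,c_7,c_9,c_{10},c_{12})$, and let $\pi_j=\delta c_j$ for $j=1,2,3$. On the hyperplane of mass $6/\delta$ we have $\pi_1=6-2\pi_2-3\pi_3-\delta\sum_{k\geq4}kc_k$, and the system reads
\begin{align*}
\dot u&=f(u,\pi_3),\\
\dot\pi_2&=(\pi_1^2-\pi_2)-(\pi_1\pi_2-\pi_3),\\
\dot\pi_3&=(\pi_1\pi_2-\pi_3)+\delta g(u,\pi_3).
\end{align*}
Here $f$ and $g$ are polynomials that do not depend on $\delta$, and $f(\cdot,1)$ is the vector field of \eqref{eq:WHsplit}. For $\delta=0$, the last two equations do not involve $u$. They have the equilibrium $(1,1)$, with Jacobian matrix
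\[
\begin{bmatrix}-4&-2\\-1&-4\end{bmatrix}
\]
and eigenvalues $-4\pm\sqrt2$. Hence there is a linearly stable periodic orbit for $\delta=0$. By Theorem~\ref{thm:persist}, there is a linearly stable positive one for small $\delta>0$. Fix such a $\delta$.

\emph{Step 3: the remaining sizes.} For $k=8$, $k=11$ and $k\geq13$, add the reaction $\C_k\to\C_{\lfloor k/2\rfloor}+\C_{\lceil k/2\rceil}$ with rate constant $1$. The reactions of Step 2 do not involve these sizes. So the vector $w$ of their concentrations solves a closed linear equation $\dot w=-w+Gw$. Since $\lfloor k/2\rfloor^2+\lceil k/2\rceil^2\leq\frac23k^2$, we have $\|G\|\leq\frac23$ in the norm of $\mathcal X$, and so $\|e^{t(G-I)}\|\leq e^{-t/3}$. The orbit of Step 2, extended by $w=0$, thus has a block triangular monodromy operator and is linearly stable within its hyperplane in $\mathcal X$. Call it $\Gamma$.

\emph{Step 4: the remaining reactions.} The system constructed so far has the form \eqref{eq:CF} and satisfies \eqref{eq:bounded}. Add $\lambda>0$ to every $a_{ij}$, and $\lambda/(i+j)$ to every $b_{ij}$. This gives (i). The perturbation is smooth on $\mathcal X$ and conserves mass, so for small $\lambda$ Theorem~\ref{thm:persist} provides an orbit as in (iii). This orbit attracts the nonnegative points of $\Gamma$, and is therefore nonnegative. Along it we have $c_1>0$ and $\dot c_{k+1}\geq\frac12a_{1k}c_1c_k-Mc_{k+1}$ for a constant $M$. Periodicity and induction on $k$ give (ii).
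\end{proof}

\section{Doubling oscillator}\label{sec:D}

The \emph{scaling hypothesis} concerns kernels that are homogeneous of degree less than one. It asserts that solutions with rapidly decaying initial data have a scaling limit, and that up to dilation this limit does not depend on the data; see \cite{DE,A,L} and the monograph \cite{BLL}. It has been proved for the constant kernel, see \cite{MP}, and for small bounded perturbations of it \cite{CT}.

The idea that mass might instead gather in a geometric sequence of peaks comes from work on kernels concentrated near the diagonal. Lauren\c cot, Niethammer and Vel\'azquez \cite{LNV} described the oscillations for the diagonal kernel, where only equal sizes merge. For degree one, Herrmann, Niethammer and Vel\'azquez \cite{HNV} gave formal and numerical evidence of instability. Bonacini, Niethammer and Vel\'azquez \cite{BNV} proved concentration in peaks for a coagulation--fragmentation equation whose coagulation kernel vanishes away from the diagonal. For such kernels, a datum supported on the powers of two stays there. We know of no earlier proof that the hypothesis fails for a strictly positive kernel and compactly supported data.

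From now on,
\[
K(x,y)=r(x)r(y),\qquad r(x)=x^{-p}.
\]
The following heuristic picture guides the proof. For large $p$, the reaction $2\C_1\to\C_2$ is almost complete before the dimers start to react, and the process then repeats at twice the size. In each cycle, side reactions such as $\C_1+\C_2\to\C_3$ move a fraction of order $2^{-p}$ of the mass away from the peak. We have to show that these errors do not accumulate. Put
\[
\eta=p^{-3},\qquad J=[1-\eta/10,\,1+\eta/10].
\]

\begin{theorem}\label{thm:main}
There is a $p_0$ with the following property. Let $p\geq p_0$, and let $c_0$ be a nonzero finite measure supported in $[x_0,(1+2^{-p})x_0]$ for some $x_0>0$. Then there are times $0=t_0<t_1<\cdots\to\infty$ such that the following statements hold for the solution of \eqref{eq:S}, where $s_k=\langle x,c_{t_k}\rangle/|c_{t_k}|$ is the mean size.
\begin{enumerate}[(i)]
\item For every $k$, we have $|s_{k+1}/s_k-2|\leq0.6^p$.
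\item The variance of $c_{t_k}/|c_{t_k}|$ is at most $p^22^{-p}s_k^2$.
\item For every $k$, there is an increasing bijection $\tau\colon[t_k,t_{k+1}]\to[0,p]$ with
\[
\big|\mu_t(s_kJ)-e^{-\tau(t)}\big|\leq0.01,\qquad
\big|\mu_t(2s_kJ)-(1-e^{-\tau(t)})\big|\leq0.01.
\]
\item The solution has no scaling limit.
\end{enumerate}
\end{theorem}

The theorem covers the monodisperse datum, and hence the discrete equation. It also covers smooth initial densities.

Before proving it, we set up the return map. Let $\nu=rc$ and $F=|\nu|$, and change time by $d\tau=F\,dt$. With $*$ denoting convolution, \eqref{eq:S} becomes
\begin{equation}\label{eq:tau}
\partial_\tau c=-\nu+\frac{\nu*\nu}{2F},
\end{equation}
or equivalently
\begin{equation}\label{eq:duhamel}
c_\tau=e^{-\tau r}c_0+\int_0^\tau e^{-(\tau-\sigma)r}\,\frac{\nu_\sigma*\nu_\sigma}{2F_\sigma}\,d\sigma.
\end{equation}
The function $F$ is bounded above. By \eqref{eq:duhamel}, it is also bounded away from zero on bounded $\tau$-intervals. Hence $t\mapsto\tau$ is a bijection of $[0,\infty)$. Equation \eqref{eq:tau} is invariant under multiplying $c$ by a positive constant, and under the substitution $(x,\tau)\mapsto(x/s,\tau/s^p)$.

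Put
\[
\eps=2^{-p},\qquad\zeta=0.9^p.
\]
We divide the sizes into a set $Z=Z_1\cup Z_2$, where errors of order $\eps$ are tolerated, and a set $H=H_0\cup H_1\cup H_2$, where they must be much smaller:
\begin{gather*}
Z_1=[0.72,\,1+\eta],\qquad Z_2=[1.45,\,2+\eta],\\
H_0=(0,\,0.72),\qquad H_1=(1+\eta,\,1.45),\qquad H_2=(2+\eta,\,\infty).
\end{gather*}
Define the weight
\[
h(x)=\begin{cases}
0&\text{on }Z,\\
\eta^3(1+\eps r(x))&\text{on }H_0,\\
(x-1)^2&\text{on }H_1,\\
x^2&\text{on }H_2.
\end{cases}
\]
Let $\mathcal P$ be the set of probability measures $P$ on $(0,\infty)$ whose support is bounded away from $0$ and which satisfy
\[
\langle x,P\rangle=1,\qquad\langle(x-1)^2,P\rangle\leq p^2\eps,\qquad\langle h,P\rangle\leq\eps\zeta.
\]

We write $A\lesssim B$ if $A\leq p^CB$ for an absolute constant $C$ and all large $p$. Constants in $O(\cdot)$ are absolute. All estimates are uniform in $P\in\mathcal P$ and $\tau\in[0,p]$.

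\begin{proposition}\label{prop:return}
Let $p$ be large, and let $c_\tau$ solve \eqref{eq:tau} with $c_0=P\in\mathcal P$. Then the following statements hold.
\begin{enumerate}[(i)]
\item The number $\theta=1/|c_p|$ satisfies $|\theta-2|\lesssim\eps$.
\item For $0\leq\tau\leq p$, we have $\mu_\tau(J)=e^{-\tau}+O(1/p)$ and $\mu_\tau(2J)=1-e^{-\tau}+O(1/p)$.
\item The image $P'$ of $\theta c_p$ under $z\mapsto z/\theta$ belongs to $\mathcal P$.
\end{enumerate}
\end{proposition}

\begin{proof}
An integral sign without limits or differential stands for $\int_0^p\cdots\,d\tau$. We will use that $\eps\zeta^2=0.405^p$ exceeds $e^{-p}$ and $2.5^{-p}$, and that $\zeta^2=0.81^p$ exceeds $0.72^{-p}\eps$, $1.45^{-p}$ and $\sqrt{\eps\zeta}$.

\emph{Step 1: the initial datum.} We have $h\geq\eta^3$ on $H$, and $\eps r\geq1/\zeta$ on $(0,0.45)$. Together with Chebyshev's inequality, this gives
\begin{equation}\label{eq:P1}
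P(J^c)\lesssim\eps,\qquad P(H)\lesssim\eps\zeta,\qquad P\big((0,0.45)\big)\lesssim\eps\zeta^2.
\end{equation}
Since $r\leq0.72^{-p}$ outside $H_0$, and $r\leq h/(\eta^3\eps)$ on $H_0$, we get
\begin{equation}\label{eq:P2}
\langle r,P|_{Z\setminus J}\rangle\lesssim\zeta^2,\qquad\langle r,P|_H\rangle\lesssim\zeta.
\end{equation}
For $|x-1|\leq\eta$ we have $r=1+O(p|x-1|)$, and therefore
\begin{equation}\label{eq:core1}
re^{-\tau r}=e^{-\tau}\big(1+O(p^2|x-1|)\big)=e^{-\tau}\big(1+O(1/p)\big).
\end{equation}
In particular $F_0\leq2$, and $e^{-\tau r}\leq2e^{-\tau}$ for all $x\leq1+\eta$.

\emph{Step 2: a lower bound for $F$.} Using \eqref{eq:duhamel}, write $\nu=\alpha+\beta+\omega+\rho$, where
\begin{align*}
\alpha_\tau&=re^{-\tau r}P|_J,&
\beta_\tau&=\int_0^\tau re^{-(\tau-\sigma)r}\,\frac{\alpha_\sigma*\alpha_\sigma}{2F_\sigma}\,d\sigma,\\
\omega_\tau&=re^{-\tau r}P|_{J^c},&
\rho_\tau&=\int_0^\tau re^{-(\tau-\sigma)r}\,\frac{\nu_\sigma*\nu_\sigma-\alpha_\sigma*\alpha_\sigma}{2F_\sigma}\,d\sigma.
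\end{align*}
Thus $\alpha$ comes from the original peak, $\beta$ from the doubled peak, $\omega$ from the other original clusters, and $\rho$ from the other new clusters. All four measures are nonnegative. We have $\int\alpha\leq P|_J$ and $\int\omega\leq P|_{J^c}$.

The inequality $x+y\geq2\sqrt{xy}$ gives
\begin{equation}\label{eq:amgm}
r(x+y)\leq\eps\sqrt{r(x)r(y)}.
\end{equation}
By Cauchy--Schwarz, $\langle r,\nu*\nu\rangle/(2F)\leq\frac\eps2\langle r,\nu\rangle$. So \eqref{eq:tau} yields $\partial_\tau F\leq-\frac12\langle r,\nu\rangle$. It follows that $F\leq2$ and $\int\langle r,\nu\rangle\leq4$, and hence
\begin{equation}\label{eq:m}
m:=\int\frac{\langle r,\nu*\nu-\alpha*\alpha\rangle}{2F}\leq2\eps.
\end{equation}

By \eqref{eq:P1} and \eqref{eq:core1}, $|\alpha_\tau|=e^{-\tau}(1+O(1/p))$. The measure $\beta$ is supported in $2J$, where $r=\eps(1+O(1/p))$. As $|\alpha|\leq F$ and $\int|\alpha|\leq1$, we obtain $|\beta_\tau|\leq\eps$. For $\tau\geq1$, integrating over $0\leq\sigma\leq1$ only and using $F\leq2$, we obtain $|\beta_\tau|\geq\eps/80$. For $\tau\leq1$ we have $|\alpha_\tau|\geq\eps$. Therefore
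\begin{equation}\label{eq:F}
e^{-\tau}+\eps=O(F_\tau).
\end{equation}

\emph{Step 3: the measure $\omega$ is small.} Write $\omega_A=\omega|_A$. On $Z_1\cup H_0$ we use $e^{-\tau r}\leq2e^{-\tau}$ and \eqref{eq:P2}. On $Z_2$ we use $r\leq1.45^{-p}$ and \eqref{eq:P1}. On $H_1\cup H_2$ we use $r\leq1$ and \eqref{eq:P1}. In view of \eqref{eq:F}, the result is
\begin{equation}\label{eq:omega}
|\omega_Z|\lesssim\zeta^2F,\qquad|\omega_H|\lesssim\zeta F.
\end{equation}
Since $\int|\omega_Z|\lesssim\eps$ and $\int|\omega_H|\lesssim\eps\zeta$, this implies
\begin{equation}\label{eq:omega2}
\int\frac{|\omega|^2}{F}\leq2\int\frac{|\omega_Z|^2+|\omega_H|^2}{F}\lesssim\eps\zeta^2.
\end{equation}

\emph{Step 4: the measure $\rho$ is small.} From the definition of $\rho$, we have $|\rho_\tau|\leq m$ and $\int\langle r,\rho\rangle\leq m$. Let $\chi=\omega+\rho$. By \eqref{eq:P1}, \eqref{eq:P2} and \eqref{eq:m}--\eqref{eq:omega},
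\[
\int|\chi|\lesssim\eps,\qquad\int\langle r,\chi\rangle\lesssim\zeta,\qquad\frac{|\chi|}{F}\lesssim\zeta+\frac m\eps.
\]
The first two bounds and Cauchy--Schwarz give $\int\langle\sqrt r,\chi\rangle\lesssim\sqrt{\eps\zeta}$. Now
\[
\nu*\nu-\alpha*\alpha=\beta*(2\alpha+\beta)+2\chi*(\alpha+\beta)+\chi*\chi,
\]
and $\sqrt r\leq2$ on the supports of $\alpha$ and $\beta$. So \eqref{eq:amgm} and Cauchy--Schwarz yield
\[
m\leq\eps\int\Big(4|\beta|+2\langle\sqrt r,\chi\rangle+\frac{|\chi|}{2F}\langle r,\chi\rangle\Big)\lesssim\eps\zeta^2+\zeta m.
\]
As $p^C\zeta\to0$, the last term can be absorbed, and
\begin{equation}\label{eq:m2}
m\lesssim\eps\zeta^2.
\end{equation}

We can now prove (i) and (ii). We have shown that $\int(F-|\alpha|)\lesssim\eps$. Also, $\int|\alpha|=\langle1-e^{-pr},P|_J\rangle$ differs from $1$ by $\lesssim\eps$. Since $\partial_\tau|c|=-F/2$, statement (i) follows.

For (ii), note that $c_\tau\geq(\alpha_\tau+\beta_\tau)/r$. The measure $\alpha_\tau/r$ is supported in $J$ and has total $e^{-\tau}+O(1/p)$. Because $|\alpha|^2/F\geq|\alpha|-(F-|\alpha|)$, the measure $\beta_\tau/r$ on $2J$ has total at least $\frac12(1-e^{-\tau})-O(1/p)$. This proves the lower bounds in (ii). The upper bounds follow because the mass equals $1$.

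\emph{Step 5: the clusters present at time $p$.} For time-dependent measures $\xi$ and $\xi'$, let
\[
[\xi,\xi']=\int\frac{\xi*\xi'}{F}.
\]
Its total is at most $\int|\xi|$ whenever $\xi'\leq\nu$. By \eqref{eq:duhamel}, $c_p\leq e^{-pr}P+\frac12[\nu,\nu]$. Hence
\begin{equation}\label{eq:decomp}
c_p\leq q_1+q_2+q_3+q_4+q_5+R_0+R_1,
\end{equation}
where
\begin{align*}
q_1&=\tfrac12[\alpha,\alpha]+[\alpha,\omega_{Z_1}],&
q_2&=[\alpha,\beta]+\tfrac12[\beta,\beta],\\
q_3&=[\alpha,\omega_{[0.45,0.72)}]+[\beta,\omega_{H_1}],&
q_4&=[\alpha,\omega_{H_1}],\\
q_5&=P|_{(1+\eta,\infty)},&
R_0&=e^{-pr}P|_{(0,1+\eta]},
\end{align*}
and $R_1=\frac12[\nu,\nu]-q_1-q_2-q_3-q_4\geq0$. We claim that
\begin{equation}\label{eq:R}
\langle1+z^2+r,\,R_0+R_1\rangle\lesssim\eps\zeta^2.
\end{equation}
On the support of $R_0$ we have $(1+z^2+r)e^{-pr}=O(e^{-p})$, which suffices. For $R_1$, expanding $[\nu,\nu]$ gives
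\[
R_1\leq[\rho,\nu]+[\omega,\omega]+[\omega_{(0,0.45)},\nu]+[\omega_{[1.45,\infty)},\nu]+[\omega_{(0,1+\eta]},\beta].
\]
The first three terms have total $\lesssim\eps\zeta^2$, by \eqref{eq:m2}, \eqref{eq:omega2} and \eqref{eq:P1}, respectively. The fourth has total at most $p\,1.45^{-p}P(J^c)\lesssim\eps\zeta^2$. For the fifth, \eqref{eq:F} gives $|\beta|/F=O(\eps e^\tau)$. Moreover, $\int re^{-\tau(r-1)}=O(p)$ for $x\leq1+\eta$, as one sees by treating $r\leq2$ and $r>2$ separately. So the fifth term has total $O(p\eps)P(J^c)\lesssim\eps^2$. Altogether, $|R_1|\lesssim\eps\zeta^2$.

Next, $R_1\leq\frac12[\nu,\nu]-\frac12[\alpha,\alpha]$, so $\langle r,R_1\rangle\leq m\lesssim\eps\zeta^2$. Finally, if $x+y>5$, then the larger of $x$ and $y$ exceeds $2.5$ and is at least $(x+y)/2$. As $|c_\tau|\leq1$, we find
\[
\langle z^2,R_1\rangle\leq25|R_1|+4\int\langle x^2,\nu|_{(2.5,\infty)}\rangle\leq25|R_1|+4p\,2.5^{2-p}\lesssim\eps\zeta^2.
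\]
This proves \eqref{eq:R}.

The measure $P'$ is a probability measure with mean $1$, and its support is bounded away from $0$. To prove (iii), it remains to check the two inequalities in the definition of $\mathcal P$.

\emph{Step 6: the weight $h$.} We have $\langle h,P'\rangle=\theta\langle h(z/\theta),c_p\rangle$. We go through the terms of \eqref{eq:decomp}, using that $|\theta-2|$ is exponentially small, and hence much smaller than $\eta$.
\begin{itemize}
\item The measure $q_1$ is supported in $[1.7,\,2+1.1\eta]$, the measure $q_2$ in $[2.99,\,4+0.4\eta]$, and the measure $q_3$ in $[1.449,\,1.73]\cup[3,\,3.46]$. Division by $\theta$ maps these sets into $Z$, so they contribute nothing.
\item For $x\in H_1$ and $y\in J$, we have $1\leq(x+y)/\theta\leq1+0.56(x-1)$. Thus $h((x+y)/\theta)\leq0.32h(x)$, and $q_4$ contributes at most $0.32\langle h,P|_{H_1}\rangle$.
\item For $q_5$ there are three cases. If $x\in H_1$, then $\frac12<x/\theta<0.73$, so $h(x/\theta)\leq2\eta^3\leq2\eta h(x)$. If $x\in Z_2$, then $x/\theta\in Z_1$, so $h(x/\theta)=0$. If $x\in H_2$, then $x/\theta>1$, so $h(x/\theta)\leq x^2/\theta^2\leq0.26h(x)$.
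\item For all $z$ we have $h(z/\theta)\leq1+z^2+2r(z)$, because $\eps r(z/\theta)=(\theta/2)^pr(z)$. By \eqref{eq:R}, the contribution of $R_0+R_1$ is $\lesssim\eps\zeta^2$.
\end{itemize}
Consequently, for large $p$,
\[
\langle h,P'\rangle\leq0.7\langle h,P\rangle+p^C\eps\zeta^2\leq\eps\zeta.
\]

\emph{Step 7: the variance.} Let $d(x)=x-1$ and $V=\langle d^2,P\rangle$. Since $\theta$ is the mean of $c_p/|c_p|$,
\begin{equation}\label{eq:var}
\langle d^2,P'\rangle=\theta^{-1}\langle(z-\theta)^2,c_p\rangle\leq\theta^{-1}\langle(z-2)^2,c_p\rangle.
\end{equation}
As $P$ has mean $1$, we have $|\langle d,P|_J\rangle|=|\langle d,P|_{J^c}\rangle|\leq10V/\eta$. So \eqref{eq:core1} and \eqref{eq:F} give
\[
|\langle d,\alpha\rangle|\lesssim\eps F,\qquad\langle d^2,\alpha\rangle\lesssim\eps F.
\]
Expanding $(x+y-2)^2=(d(x)+d(y))^2$, we obtain
\[
\langle(z-2)^2,q_1\rangle=\int\frac{|\alpha|\,\langle d^2,\alpha+\omega_{Z_1}\rangle+|\omega_{Z_1}|\,\langle d^2,\alpha\rangle+\langle d,\alpha+2\omega_{Z_1}\rangle\langle d,\alpha\rangle}{F}.
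\]
The first term contributes at most $\langle d^2,P|_{Z_1}\rangle$. The other two contribute $\lesssim\eps\int(|\omega|+\eps F)\lesssim\eps^2$.

The measure $q_2$ has total at most $\int|\beta|\leq p\eps$, so it contributes at most $5p\eps$. The measures $q_3$, $q_4$ and $q_5|_{H_1}$ are supported in $(0,4)$ and have total $O(P(H))\lesssim\eps\zeta$. For $x\geq1.45$ we have $(x-2)^2\leq1.5(x-1)^2$, so the rest of $q_5$ contributes at most $1.5\langle d^2,P|_{[1.45,\infty)}\rangle$. Adding \eqref{eq:R}, we arrive at
\[
\langle(z-2)^2,c_p\rangle\leq1.5V+6p\eps.
\]
By \eqref{eq:var}, $\langle d^2,P'\rangle\leq0.76p^2\eps+4p\eps\leq p^2\eps$ for large $p$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Normalise $c_0$ to a probability measure $P_0$ with mean $1$. It is supported in $[1-\eps,1+\eps]$, so $P_0\in\mathcal P$. By the two invariances of \eqref{eq:tau}, we can iterate Proposition~\ref{prop:return}. Namely, given $t_k$, let
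\[
\tau(t)=s_k^{-p}\int_{t_k}^t\langle r,c_{t'}\rangle\,dt',
\]
and define $t_{k+1}$ by $\tau(t_{k+1})=p$. By induction, the image of $c_{t_k}/|c_{t_k}|$ under $x\mapsto x/s_k$ lies in $\mathcal P$ for all $k$, and $s_{k+1}/s_k$ is the corresponding number $\theta$. This gives (i), (ii) and (iii) for large $p$. Since $\sum_kp\,s_k^p=\infty$, we have $t_k\to\infty$.

To prove (iv), suppose that the image $\widetilde\mu_t$ of $\mu_t$ under $x\mapsto x/s(t)$ converges weakly to a probability measure $\mu_\infty$ on $(0,\infty)$. By (iii), the interval $(s_k/s(t_k))J$ has $\widetilde\mu_{t_k}$-measure at least $0.99$. By tightness, a subsequence of $s_k/s(t_k)$ converges to some $y\in(0,\infty)$. Then $\mu_\infty([y/1.1,\,1.1y])\geq0.99$, and so
\[
\widetilde\mu_t\big((y/1.2,\,1.2y)\big)\geq0.9\quad\text{for all large }t.
\]
However, every $[t_k,t_{k+1}]$ contains a time with $\tau(t)=\log2$. At that time, each of $s_kJ$ and $2s_kJ$ has $\mu_t$-measure at least $0.49$. An interval whose endpoints have ratio $1.44$ misses one of these two sets, so its measure is at most $0.51$. This is a contradiction.
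\end{proof}

The oscillation is visible in the moments $M_j=\langle x^j,c_t\rangle$. The scale-invariant ratio $M_0M_2/M_1^2$ is at most $1+p^22^{-p}$ at the times $t_k$. By Proposition~\ref{prop:return}(ii), it is at least $\frac98-O(1/p)$ at the times with $\tau=\log2$.

Several questions are left open:
\begin{enumerate}[(i)]
\item What is the smallest $p$ for which the scaling hypothesis fails? We have not computed a value of $p_0$.
\item Does the map $P\mapsto P'$ have an attracting fixed point, so that the rescaled solution is asymptotically periodic in $\log t$?
\item Can the hypothesis fail for a strictly positive kernel of degree in $[0,1)$?
\item Can equation \eqref{eq:CF} have a limit cycle when the coagulation kernel is constant?
\end{enumerate}

\end{document}
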